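\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsfonts}

\def\A{{\mathcal A}}
\def\M{{\mathcal M}}
\def\T{{\mathcal T}}
\def\cE{{\mathcal E}}
\def\cO{{\mathcal O}}
\def\cS{{\mathcal S}}
\def\bC{{\mathbb C}}
\def\bE{{\mathbb E}}
\def\bF{{\mathbb F}}
\def\bH{{\mathbb H}}
\def\bQ{{\mathbb Q}}
\def\bR{{\mathbb R}}
\def\bZ{{\mathbb Z}}
\def\Sp{{\rm Sp}}
\def\LG{{\rm LG}}
\def\CH{{\rm CH}}
\def\spe{{\rm sp}}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{NON-ORDINARY ISOGENY CLASSES IN HODGE GENERIC FAMILIES}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the largest codimension which forces the reduction of a
Hodge generic subvariety of $\A_g$ to meet every isogeny class of given
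slope index $s<g$. It equals $\lfloor s^2/4\rfloor$ in every
characteristic $p$. As an application, all abelian fivefolds and
sixfolds of slope index $g-1$ are isogenous to Jacobians of smooth curves.
\end{abstract}

\maketitle

\section{Introduction}

We consider subvarieties $V$ of the moduli space $\A_g$ of principally
polarized abelian varieties, and ask which isogeny classes they meet.
When $V$ is the Torelli locus, this is the question of which abelian
varieties are isogenous to Jacobians. Over $\bar\bQ$ a proper subvariety
always misses some isogeny class, see Chai and Oort \cite{CO1}, Tsimerman
\cite{Ts}, Masser and Zannier \cite{MZ}. Over $\bar\bF_p$, Shankar and
Tsimerman \cite{ST} conjecture that a sufficiently large and general $V$
meets every isogeny class in a given Newton stratum. They prove that an
abelian fourfold of $p$-rank at most 2 is isogenous to the Jacobian of a
stable curve. Their argument uses that the Torelli locus is an ample
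divisor in $\A_4$, and they point out that its intersections with Newton
strata are hard to control in higher genus, see \cite[\S 2.3]{ST}.

Equation \eqref{index} attaches to an abelian variety $A$ in
characteristic $p$ an integer $s$ between 0 and $g$, which depends only
on the Newton polygon. We show that the reduction of any Hodge generic
$V$ meets the isogeny class of $A$ as soon as
$$\operatorname{codim} V\ \leq\ \lfloor s^2/4\rfloor .$$
The bound is sharp for each $s<g$, and no prime $p$ is excluded. For the
Torelli locus it covers three Newton strata in dimension 5 and three in
dimension 6. For example, if $E$ is a supersingular and $E'$ an ordinary
elliptic curve, then $E'\times E^5$ is isogenous to the Jacobians of
infinitely many smooth curves of genus 6. The ordinary case of the
conjecture in \cite{ST} remains open.

As in \cite{ST}, we intersect $V$ with one of Oort's isogeny leaves
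\cite{Oo3}. In higher codimension ampleness is not available, so we
compute the intersection number. It does not change when $V$ is moved by
a Hecke correspondence. By equidistribution it is therefore the integral
over $V(\bC)$ of an invariant differential form. The Hodge--Tate period
map shows that this form comes from a single Schubert class, and the
Ax--Schanuel theorem shows that the integral is positive. The passage
from equidistribution to invariant forms is in the spirit of Tayou and
Tholozan \cite{TT}. For the use of Ax--Schanuel to obtain intersections
of the expected dimension see Eterovi\'c and Scanlon \cite{ES}, Khelifa
and Urbanik \cite{KU}.

\section{Isogeny Classes and Newton Polygons}

Let $k$ be an algebraically closed field of characteristic $p>0$. Let
$g\geq 2$ and $N=g(g+1)/2$. We write $A_x$ for the abelian variety
belonging to a moduli point $x$ and $\theta_x$ for its polarization. We
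call $x$ decomposable if $(A_x,\theta_x)$ is a non-trivial product. The
decomposable points form a closed set. The Hodge bundle is denoted by
$\bE$, and $\lambda_j=c_j(\bE)$. The class $\lambda_1$ is ample.

\medskip

{\it Slopes.} Let $\nu_1\leq\dots\leq\nu_{2g}$ be the Newton slopes of an
abelian variety $A$ of dimension $g$ over $k$.

\begin{definition}
The {\bf slope index} of $A$ is the integer
\begin{equation}\label{index}
s(A)=\sum_{j=1}^{2g}\min(\nu_j,1-\nu_j)=2(\nu_1+\dots+\nu_g).
\end{equation}
\end{definition}

Thus $s(A)=g$ if and only if $A$ is supersingular, and $s(A)\geq 2$ if
and only if the $p$-rank of $A$ is at most $g-2$. Let $\xi_s$ be the
Newton polygon in which $1/2$ has multiplicity $2s$, while 0 and 1 each
have multiplicity $g-s$. Since $0\leq \nu_j\leq 1/2$ for $j\leq g$, the
polygon of $A$ lies on or above $\xi_s$ if and only if $s(A)\geq s$.

\medskip

{\it Reduction of a subvariety.} Let $K$ be a subfield of $\bC$ and $R$ a
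discrete valuation ring with fraction field $K$, whose residue field is
embedded in $k$. Let $V\subset\A_{g,K}$ be closed and geometrically
irreducible. We denote by $V_k$ the fiber over $k$ of its closure in
$\A_{g,R}$. We call $V$ {\bf Hodge generic} if some point of $V(\bC)$ has
Mumford--Tate group ${\rm GSp}_{2g}$. A very general point of $V(\bC)$
then has this property.

\bigskip

{\bf Main Theorem:}
{\it Let $V\subset\A_{g,K}$ be Hodge generic of codimension $c$, and let
$A$ be an abelian variety of dimension $g$ over $k$ with
$c\leq\lfloor s(A)^2/4\rfloor$. Then:

i) There is a point $y\in V_k(k)$ such that $A_y$ is isogenous to $A$.

ii) If $A$ is not supersingular, there are infinitely many indecomposable
such points.}

\medskip

For every $p$, $g$ and $s<g$, claim i) fails for suitable $V$, $k$, $A$
with $s(A)=s$ and $c=\lfloor s^2/4\rfloor+1$, see 4.3. Jacobians are
treated in section 5.

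\subsection{Correspondences}

Fix $n\geq 3$ prime to $p$, and a prime $\ell\nmid pn$. We may replace
$K$ by a finite extension and $R$ by a discrete valuation ring above it,
so we assume $\zeta_n\in K$. Let $X$ be the moduli scheme over $R$ of
principally polarized abelian varieties of dimension $g$ with symplectic
level $n$ structure. It is smooth and quasi-projective, and
$X(\bC)=\Gamma\backslash\bH$, where $\bH$ is the Siegel upper half space
and $\Gamma$ is the principal congruence subgroup of level $n$. From now
on we replace $V$ by a geometrically irreducible component of its
preimage in $X_K$.

An element $h\in\Sp_{2g}(\bZ[1/\ell])$ with $h\equiv 1\bmod n$ defines a
Hecke correspondence
$$q_1,q_2:X_h\to X .$$
Both maps are finite \'etale over $R$, of the same degree $D_h$, and
$q_1^*\bE\cong q_2^*\bE$. Corresponding points are isogenous. Hecke
orbits are taken with respect to these correspondences.

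For $m\geq 1$ and a closed set $Z\subset X_k$, let $\Sigma_m(Z)$ be the
set of $x$ for which there exist $y\in Z$ and an isogeny
$\varphi:A_x\to A_y$ with $\varphi^*\theta_y=m\theta_x$. The scheme of
triples $(x,y,\varphi)$ is proper over $X_k$ by either projection, see
\cite[VII.4]{FC}. Hence $\Sigma_m(Z)$ is closed, and it is complete if
$Z$ is a point.

Let $W_s\subset X_k$ be the locus where the Newton polygon equals
$\xi_s$. By Oort \cite{Oo2} its closure consists of the points whose
polygon lies on or above $\xi_s$, that is,
\begin{equation}\label{closure}
\overline W_s=\{x\in X_k\, :\, s(A_x)\geq s\}.
\end{equation}
For $s<g$ it is irreducible, see Chai and Oort \cite{CO2}.

\begin{lemma}\label{chai}
Let $Z$ be either $\overline W_s$ with $s<g$, or the closure of the Hecke
orbit of a non-supersingular point. Let $z$ be a geometric generic point
of $Z$. Then ${\rm End}(A_z)=\bZ$, and $A_z$ is not isogenous to an
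abelian variety defined over $k$.
\end{lemma}

\begin{proof}
The smooth locus of $Z$ is stable under the Hecke correspondences, they
act transitively on its components, and $z$ is not supersingular. Under
these hypotheses the $\ell$-adic monodromy group is
$\Sp_{2g}(\bZ_\ell)$, by Chai \cite[\S 4]{Ch}. Both claims follow.
\end{proof}

\subsection{Isogeny leaves}

Put $i=\lfloor s^2/4\rfloor$. A complete irreducible subvariety of $W_s$
of dimension $i$ will be called a leaf.

\begin{lemma}\label{leaves}
Let $s<g$.

a) Every complete subvariety of $W_s$ has dimension at most $i$. Every
point of $W_s$ lies on a leaf, and all points of a leaf are isogenous.

b) For $\alpha\in\CH^i(X_k)_\bQ$, the ratio
$\deg(\alpha\cap[L])/\deg(\lambda_1^i\cap[L])$ is the same for all leaves
$L$.
\end{lemma}

\begin{proof}
Since $W_s$ is irreducible, Oort's product theorem \cite[5.3]{Oo3} gives
integral schemes $T,J$ and a finite surjective morphism
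$$\Phi:T\times J\to W_s$$
such that each $\Phi(T\times\{u\})$ is a central leaf and each
$\Phi(\{t\}\times J)$ is an isogeny leaf. An isogeny leaf lies in one
isogeny class and is complete \cite[4.11]{Oo3}. Its dimension is
$\sum_{j=1}^g\lfloor\xi_s(j)\rfloor=i$, by the dimension formulas for
Newton strata and central leaves \cite{Oo4}.

A central leaf lies in a single Ekedahl--Oort stratum, and these strata
are quasi-affine \cite{Oo1}. So $T$ contains no complete curve. If
$L\subset W_s$ is complete and irreducible, a component of $\Phi^{-1}(L)$
dominating $L$ therefore lies in some $\{t\}\times J$. This proves a),
and shows that the leaves are exactly the sets $\Phi(\{t\}\times J)$.

The cycle $\Phi_*[\{t\}\times J]$ is a positive multiple of the
corresponding leaf. The degrees of $\alpha$ and $\lambda_1^i$ on it do
not depend on $t$, because $T$ is connected and $J$ is complete. This
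proves b).
\end{proof}

\section{Schubert Classes of the Hodge Bundle}

Let $\LG_g$ be the Grassmannian of Lagrangian subspaces of a symplectic
space of dimension $2g$, and $\cS$ its tautological bundle. All
partitions $\mu=(\mu_1>\dots>\mu_t>0)$ below are strict, with
$\mu_1\leq g$. For an isotropic flag $F_1\subset\dots\subset F_g$, the
Schubert variety
$$\Omega_\mu=\{\Lambda\,:\,\dim(\Lambda\cap F_{g+1-\mu_r})\geq r
\ \text{ for }1\leq r\leq t\}$$
has codimension $|\mu|=\sum\mu_r$. We need the following facts, see
Pragacz \cite{Pr}.

The class of $\Omega_\mu$ is an integral polynomial
$\sigma_\mu(\cS^\vee)$ in the Chern classes of $\cS^\vee$. This
polynomial does not depend on $g$, and it vanishes on bundles of rank
less than $\mu_1$. The Schubert classes form a basis of $H^*(\LG_g)$.
The dual basis is $\sigma_{\mu^*}$, where $\mu^*$ is the complement of
$\mu$ in $\{1,\dots,g\}$. The class $\sigma_1=c_1$ is ample, and a
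product of Schubert classes is a non-negative combination of Schubert
classes.

We view $\bH$ as an open subset of $\LG_g(\bC)$ and fix $o\in\bH$. The
compact symplectic group $U$ acts transitively on $\LG_g(\bC)$, and $o$
has the same stabilizer $U_0$ in $U$ as in $\Sp_{2g}(\bR)$. Evaluation at
$o$ identifies the $\Sp_{2g}(\bR)$-invariant forms on $\bH$ with the
$U$-invariant forms on $\LG_g(\bC)$, hence with the ring
$H^*(\LG_g,\bR)$. The Chern forms of $\bE$ correspond to the Chern
classes of $\cS^\vee$. We write $\sigma_\mu$ for the resulting invariant
form on $X(\bC)$, which represents $\sigma_\mu(\bE)$. Algebraic
subvarieties of $X(\bC)$ have finite volume for the K\"ahler form
$\sigma_1$, see Mumford \cite{Mu}, so bounded forms are integrable on
them.

\subsection{Hodge generic subvarieties}

Let $\pi:\bH\to X(\bC)$ be the projection. We use the Ax--Schanuel
theorem of Mok, Pila and Tsimerman \cite[Theorem 1.1]{MPT} in the
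following form. If $\Omega\subset\LG_g(\bC)$ is an irreducible
subvariety, and $Z$ is an analytic component of $\Omega\cap\pi^{-1}(V)$
with $\dim Z>\dim\Omega+\dim V-N$, then $\pi(Z)$ lies in a proper weakly
special subvariety.

\begin{lemma}\label{positive}
If $V$ is Hodge generic of dimension $d$, then
$\int_{V(\bC)}\sigma_\mu>0$ for every $\mu$ with $|\mu|=d$.
\end{lemma}

\begin{proof}
Let $G=\Sp_{2g}(\bC)$ and let $\Omega^0$ be the smooth locus of
$\Omega_\mu$. Choose $v_0\in\bH$ above a smooth point of $V(\bC)$ with
Mumford--Tate group ${\rm GSp}_{2g}$, and $\gamma_0\in G$ with
$v_0\in\gamma_0\Omega^0$. Since $\Sp_{2g}$ is almost simple, no proper
weakly special subvariety of positive dimension contains $\pi(v_0)$. By
Ax--Schanuel, $v_0$ is an isolated point of
$\gamma_0\Omega^0\cap\pi^{-1}(V)$.

Let $\Delta$ be a small neighborhood of $v_0$ in $\pi^{-1}(V)$. The set
$$\{(v,\gamma)\in\Delta\times G\,:\,v\in\gamma\Omega^0\}$$
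is a complex manifold of the same dimension as $G$. The point
$(v_0,\gamma_0)$ is isolated in its fiber over $G$. So the projection to
$G$ is open near this point, and by Sard's theorem it has a regular point
$(v,\gamma)$. This means that $\Delta$ and $\gamma\Omega^0$ are
transversal at $v$.

It remains to prove the following statement about a complex $d$-plane $P$
tangent to $\bH$. The value of $\sigma_\mu$ on $P$ is non-negative, and
it is positive if some $G$-translate of $\Omega^0$ through the base point
of $P$ is transversal to $P$.

By invariance we may assume that the base point is $o$. The
$U$-invariant form representing $[\Omega_\mu]$ is the average of the
currents $[u\Omega_\mu]$, $u\in U$. By Poincar\'e's formula (see Howard
\cite{Ho}), its value on $P$ is the integral over
$\{u\in U:o\in u\Omega^0\}$ of a non-negative continuous function. This
function is positive where $u\Omega^0$ is transversal to $P$. Now let
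$\gamma\Omega^0$ pass through $o$ transversally to $P$. Write
$\gamma=\gamma'u$ with $u\in U$ and $\gamma'o=o$. The stabilizer of $o$
in $G$ acts on the tangent space through ${\rm GL}_g(\bC)$, in which
$U_0$ is Zariski dense. Hence $u_0u\Omega^0$ is transversal to $P$ for
some $u_0\in U_0$, and the integral is positive.
\end{proof}

\subsection{The supersingular locus}

Let $s\geq 2$. Let $X^{(s)}$ be the moduli scheme of level $n$ in
dimension $s$, taken over the Witt ring $W(\bar\bF_p)$, and let $S$ be
the supersingular locus of its special fiber. It is projective of pure
dimension $i=\lfloor s^2/4\rfloor$, see Li and Oort \cite{LO}. Put
$$\delta=(s-1,\,s-3,\,s-5,\,\dots),\qquad\text{so that }|\delta|=i.$$

\begin{lemma}\label{vanish}
If $|\mu|=i$ and $\mu\neq\delta$, then $\deg(\sigma_\mu(\bE)\cap[S])=0$.
\end{lemma}

\begin{proof}
Here $\bE$ has rank $s$, so we may assume $\mu_1\leq s$. Since $\mu$ is
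not contained in $\delta$, it has a part $\mu_r\geq s+2-2r$. Put
$j=s+1-\mu_r$. Then
\begin{equation}\label{rj}
r>j/2 .
\end{equation}
Let $q$ be a prime which does not divide $|\Sp_{2s}(\bF_p)|$. In
particular $q\neq p$. We show that $\sigma_\mu(\bE)$ vanishes in
$H^{2i}(S,\bF_q)$, where Tate twists are omitted. The degree is then an
integer divisible by infinitely many primes, hence zero.

Let $\T$ be the tube of $S$ over $\bC_p$, i.e.\ the geometric generic
fiber of the formal completion of $X^{(s)}$ along $S$. As $X^{(s)}$ is
smooth, Berkovich's comparison theorem for vanishing cycles
\cite[\S 3]{Be} gives an isomorphism
$$H^*(S,\bF_q)\cong H^*(\T,\bF_q).$$
It is compatible with the restriction of classes from $X^{(s)}$, in
particular with the Chern classes of $\bE$.

Fix $\bZ_p(1)\cong\bZ_p$, and let $\T_\infty\to\T$ be the cover which
trivializes the $p$-adic Tate module with its pairing. Its group
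$\Sp_{2s}(\bZ_p)$ has pro-order prime to $q$. By averaging, pull-back to
$\T_\infty$ is injective on cohomology with coefficients in $\bF_q$. On
$\T_\infty$ the Hodge--Tate filtration embeds the Lie algebra $\bE^\vee$
as a Lagrangian subbundle of $\cO^{2s}$. This is Scholze's period map
\cite[\S III.3]{Sc}
$$\pi_{HT}:\T_\infty\to\LG_s,\qquad \pi_{HT}^*\,\cS^\vee\cong\bE .$$
Define $\Omega_\mu\subset\LG_s$ by an isotropic flag $F$ in $\bQ_p^{2s}$.
The class $\sigma_\mu(\cS^\vee)$ vanishes on the complement of
$\Omega_\mu$. So it suffices to show that the image of $\pi_{HT}$ avoids
$\Omega_\mu$. Since $\Omega_\mu$ is Zariski closed, this can be checked
on points of rank one.

Such a point is an abelian variety with supersingular reduction over a
complete algebraically closed extension $C$ of $\bC_p$. Let
$\Lambda\subset C^{2s}$ be its image. Let $\cE$ be the vector bundle on
the Fargues--Fontaine curve of $C$ attached to the isocrystal of its
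$p$-divisible group. Then $\cE\cong\cO(1/2)^{\oplus s}$ is semistable of
slope $1/2$. By Scholze and Weinstein \cite[\S 5.1]{SW}, $\cE$ is the
subsheaf of $\bQ_p^{2s}\otimes\cO(\infty)$ of sections whose polar part
at $\infty$ lies in $\Lambda$. The subbundle
$\cE\cap(F_j\otimes\cO(\infty))$ therefore has rank $j$ and degree
$\dim(\Lambda\cap(F_j\otimes C))$. Semistability and \eqref{rj} give
$$\dim(\Lambda\cap(F_j\otimes C))\leq j/2<r .$$
Thus $\Lambda\notin\Omega_\mu$.
\end{proof}

\begin{remark}
The last inequality is a case of Fargues' comparison of the
Harder--Narasimhan and Newton polygons of a $p$-divisible group.

The lemma says that $S$ has the Chern numbers of a multiple of
$\sigma_{(s,s-2,\dots)}$. For $s\leq 4$ this is the monomial
$\lambda_s\lambda_{s-2}\cdots$ given by van der Geer and Harashita
\cite[Theorem 1.1]{GH}. For $s=5$ the two statements disagree, since
$\lambda_5\lambda_3\lambda_1=\sigma_{(5,3,1)}+2\sigma_{(5,4)}$. We do not
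use \cite{GH}. The Main Theorem needs only that the numbers
$\deg(\sigma_\mu(\bE)\cap[S])$ are non-negative, which follows from
either statement.
\end{remark}

\section{Proof of Main Theorem}

Let $2\leq s\leq g$ and $i=\lfloor s^2/4\rfloor$. Fix an ordinary
principally polarized abelian variety $B$ of dimension $g-s$ over $k$,
with level $n$ structure. Let $Y$ be the push-forward of $[S_k]$ to $X_k$
under $A'\mapsto B\times A'$. It is a non-zero effective cycle of
dimension $i$, with complete support in $W_s$. Define
$$f(z)=\deg(\spe(z)\cap Y),\qquad z\in\CH^i(X_K)_\bQ ,$$
where $\spe$ is specialization to $X_k$. Specialization commutes with
Chern classes, flat pull-back and proper push-forward, see Fulton
\cite[20.3]{Fu}.

\subsection{The intersection number}

\begin{prop}\label{number}
There is a constant $b>0$ such that for every subvariety $V\subset X_K$
of codimension $c\leq i$,
\begin{equation}\label{formula}
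f(\lambda_1^{i-c}\,[V])=b\int_{V(\bC)}\sigma_1^{\,i-c}\wedge\sigma_{\delta^*},
\end{equation}
where $\delta^*$ is the complement of $\delta$ in $\{1,\dots,g\}$.
\end{prop}

\begin{proof}
We first show that $f(z)$ depends only on the class of $z$ in
$H^{2i}(X(\bC),\bQ)$. The scheme $X$ has a smooth compactification over
$R$ whose boundary is a relative normal crossings divisor
\cite[IV.6.7]{FC}. So the $\ell$-adic cohomology groups of its geometric
fibers form a lisse sheaf on ${\rm Spec}\,R$. The cycle class of the
closure of $z$ in the regular scheme $X$ gives a section of this sheaf,
whose values are the classes of $z$ and $\spe(z)$. If $z$ is
homologically trivial, then so is $\spe(z)$. As $Y$ has complete support,
$f(z)=0$ in this case.

Thus $f$ extends to a linear form on $H^{2i}(X(\bC),\bR)$. By Poincar\'e
duality there is a closed form $\eta$ of degree $2N-2i$ on $X(\bC)$, with
compact support, such that
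\begin{equation}\label{eta}
f(z)=\int_{X(\bC)}{\rm cl}(z)\wedge\eta .
\end{equation}

Next put $T_h=D_h^{-1}q_{2*}q_1^*$ and $T_h'=D_h^{-1}q_{1*}q_2^*$. We
claim that
\begin{equation}\label{hecke}
f(T_hz)=f(z).
\end{equation}
The left side equals $\deg(\spe(z)\cap T_h'Y)$. If $s=g$, then $T_h'Y=Y$,
because $q_1,q_2$ are \'etale and the supersingular locus has the same
preimage under both. If $s<g$, then $Y$ and $T_h'Y$ are both positive
combinations of leaves. They have the same degree with respect to
$\lambda_1^i$, because $q_1^*\lambda_1=q_2^*\lambda_1$. So \eqref{hecke}
follows from Lemma \ref{leaves} b).

From \eqref{eta} and \eqref{hecke} we get, for every $h$,
\begin{equation}\label{moved}
f(\lambda_1^{i-c}[V])=\int_{V(\bC)}\sigma_1^{\,i-c}\wedge T_h'\eta .
\end{equation}
Choose a sequence of $h$ with $D_h\to\infty$. Hecke points are
equidistributed: for a continuous function with compact support on
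$\Gamma\backslash\Sp_{2g}(\bR)$, the Hecke averages converge at every
point to its mean value, see Clozel, Oh and Ullmo \cite{COU}, Eskin and
Oh \cite{EO}. The form $\eta$ is a $U_0$-equivariant function on this
space, with values in an exterior power of the cotangent space at $o$.
Hence the forms $T_h'\eta$ are uniformly bounded and converge pointwise
to the invariant form $\eta_0$ given by the mean value of $\eta$. Since
$V(\bC)$ has finite volume, dominated convergence shows that
\eqref{moved} holds with $\eta_0$ in place of $T_h'\eta$.

It remains to compute $\eta_0$. Write
$\eta_0=\sum_{|\mu|=i}b_\mu\sigma_{\mu^*}$, and let $v>0$ be the integral
of $\sigma_{(g,g-1,\dots,1)}$ over $X(\bC)$. As $\sigma_\mu$ is
invariant and $\eta_0$ is the mean value of $\eta$,
$$v\,b_\mu=\int_{X(\bC)}\sigma_\mu\wedge\eta_0
=\int_{X(\bC)}\sigma_\mu\wedge\eta=f(\sigma_\mu(\bE)).$$
The constant factor $B$ adds a trivial summand to the Hodge bundle. So
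the right side equals $\deg(\sigma_\mu(\bE)\cap[S])$, which vanishes for
$\mu\neq\delta$ by Lemma \ref{vanish}. Thus $\eta_0=b\,\sigma_{\delta^*}$
with $b=b_\delta$. Finally $f(\lambda_1^i)=n_\delta\, v\,b$, where
$n_\delta\geq 0$ is the coefficient of $\sigma_\delta$ in $\sigma_1^i$.
Since $\lambda_1$ is ample, $f(\lambda_1^i)>0$, and so $b>0$.
\end{proof}

Now let $V$ be Hodge generic of codimension $c\leq i$. The form
$\sigma_1^{\,i-c}\wedge\sigma_{\delta^*}$ is a non-negative combination
of the $\sigma_\mu$ with $|\mu|=N-c=\dim V$. It is not zero, because
$\sigma_1$ is ample on $\LG_g$ and $\dim\Omega_{\delta^*}=i\geq i-c$.
Lemma \ref{positive} and \eqref{formula} give
\begin{equation}\label{pos}
\deg\big(\lambda_1^{i-c}\,\spe[V]\cap Y\big)>0 .
\end{equation}
The class $\spe[V]$ is represented by a cycle supported on $V_k$. So
$V_k$ meets the support of $Y$. For $s=g$ this proves claim i) of the
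Main Theorem, since all supersingular abelian varieties of dimension $g$
over $k$ are isogenous.

\subsection{The non-supersingular case}

Let $s=s(A)<g$. We show first that there is an $m$ with
\begin{equation}\label{uniform}
\overline W_s\subset\Sigma_m(V_k).
\end{equation}
If $s\leq 1$, then $c=0$ and we take $m=1$. Let $s\geq 2$. By \eqref{pos}
and Lemma \ref{leaves} b), the class $\lambda_1^{i-c}\,\spe[V]$ has
positive degree on every leaf. Hence $V_k$ meets every leaf. By Lemma
\ref{leaves} a), every point of $W_s(k)$ is isogenous to a point of
$V_k(k)$.

This holds for any algebraically closed field containing the residue
field of $R$. We apply it to an algebraic closure of the function field
of $W_s$ and to the geometric generic point $w$ of $W_s$. We get a point
$y$ of $V_k$ over this field and an isogeny $\varphi:A_w\to A_y$. By
Lemma \ref{chai}, ${\rm End}(A_w)=\bZ$, so
$\varphi^*\theta_y=m\theta_w$ for some $m$. Since $\Sigma_m(V_k)$ is
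closed and $W_s$ is irreducible, \eqref{uniform} follows.

Choose $x\in X(k)$ with $A_x$ isogenous to $A$. By \eqref{closure}, the
Hecke orbit of $x$ lies in $\overline W_s$. Let $D\subset X_k$ be the
union of the decomposable locus and an arbitrary finite set of
$k$-points. Suppose that the orbit lies in $\Sigma_m(D)$. Then so does
its closure. At a geometric generic point of this closure, the abelian
variety is then either not simple or isogenous to one defined over $k$.
Both are excluded by Lemma \ref{chai}.

So the orbit contains a point $x'\notin\Sigma_m(D)$. By \eqref{uniform},
$x'\in\Sigma_m(\{y\})$ for some $y\in V_k(k)$. Then $A_y$ is isogenous to
$A$, and $y\notin D$. As the finite set was arbitrary, there are
infinitely many indecomposable such $y$. The map $X\to\A_g$ is finite, so
claims i) and ii) follow.

\qed

\subsection{Sharpness}

\begin{lemma}\label{miss}
Let $s<g$, and let $Z\subset X_k$ be closed with
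$\dim(Z\cap W_s)<\dim W_s-\lfloor s^2/4\rfloor$. Then the geometric
generic point of $W_s$ is isogenous to no geometric point of $Z$.
\end{lemma}

\begin{proof}
Otherwise $W_s\subset\Sigma_m(Z)$ for some $m$, as in 4.2. Isogenies
preserve the Newton polygon, so $W_s$ is covered by the complete sets
$\Sigma_m(\{y\})\subset W_s$ with $y\in Z\cap W_s$. Each of them has
dimension at most $\lfloor s^2/4\rfloor$, by Lemma \ref{leaves} a). This
contradicts the hypothesis.
\end{proof}

Let $s<g$ and $c=\lfloor s^2/4\rfloor+1$, so that $c<N$. Let $O$ be the
localization of $\bZ[\zeta_n]$ at a prime $\mathfrak p$ above $p$, and
embed the level $n$ moduli scheme in a projective space over $O$. Take
$c$ linear forms whose coefficients $t$ are algebraically independent
complex numbers. Let $R$ be the localization of $O[t]$ at
$\mathfrak p\,O[t]$, and let $V\subset X_K$ be their common zero locus.

By Bertini's theorem $V$ is geometrically irreducible of codimension $c$.
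It is Hodge generic, because its generic point maps to the generic point
of the moduli scheme over $\bQ(\zeta_n)$, and special subvarieties are
defined over $\bar\bQ$. The reduction of $V$ lies in a generic linear
section of codimension $c$, so it meets $W_s$ in dimension at most
$\dim W_s-c$. By Lemma \ref{miss} it misses an isogeny class of slope
index $s$, over a suitable $k$. The same is true for the image of $V$ in
$\A_g$.

\begin{remark}
If $A$ has slopes other than $0$, $1/2$, $1$, its isogeny leaves can have
dimension larger than $\lfloor s(A)^2/4\rfloor$. We have not determined
the best bound for each such Newton polygon separately.
\end{remark}

\section{Jacobians}

An abelian variety has slope index $g-1$ if and only if, for some
$d\geq 0$, the slopes $\frac d{2d+1}$ and $\frac{d+1}{2d+1}$ each occur
$2d+1$ times and all other slopes are $1/2$. For $g=5,6$ these polygons
are displayed in Table \ref{tab}, where exponents denote multiplicities.

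\begin{table}[!ht]
\renewcommand\arraystretch{1.6}
\[
\begin{array}{|c|c|c|c|}
\hline
g & d=0 & d=1 & d=2\\
\hline
5 & 0,\ (\frac12)^8,\ 1 & (\frac13)^3,\ (\frac12)^4,\ (\frac23)^3
  & (\frac25)^5,\ (\frac35)^5\\
\hline
6 & 0,\ (\frac12)^{10},\ 1 & (\frac13)^3,\ (\frac12)^6,\ (\frac23)^3
  & (\frac25)^5,\ (\frac12)^2,\ (\frac35)^5\\
\hline
\end{array}
\]
\caption{Newton polygons of slope index $g-1$}
\label{tab}
\end{table}

\begin{theorem}\label{jac}
Let $A$ be a non-supersingular abelian variety of dimension $g$ over an
algebraically closed field of characteristic $p>0$. Assume that either
$g=4$ and the $p$-rank of $A$ is at most 2, or $g=5,6$ and the Newton
polygon of $A$ is in Table \ref{tab}. Then $A$ is isogenous to the
Jacobians of infinitely many non-isomorphic smooth curves of genus $g$.
For $g=5$ the curves can be taken of gonality at most 3.
\end{theorem}

\begin{proof}
Let $\M_g^{ct}$ be the moduli space of stable curves of compact type. The
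Torelli map $\M_g^{ct}\to\A_g$ is proper over $\bZ$. Let $V$ be its image
over $\bQ$, and take $R=\bZ_{(p)}$. Then $V$ is Hodge generic, because
the monodromy group of $\M_g$ is $\Sp_{2g}(\bZ)$. For $g=4,5,6$ its
codimension is $1,3,6$, while $\lfloor s(A)^2/4\rfloor$ is at least
$1,4,6$ respectively. So claim ii) of the Main Theorem applies. By
properness every point of $V_k$ is the Jacobian of a stable curve of
compact type. This curve is smooth if the point is indecomposable.

For $g=5$ we may instead take for $V$ the closure of the locus of
Jacobians of curves of gonality at most 3. It is irreducible of
codimension 4. It is Hodge generic, because it contains the hyperelliptic
locus, whose monodromy group has finite index in $\Sp_{10}(\bZ)$. A
smooth specialization of such curves again has gonality at most 3.
\end{proof}

\begin{remark}
For $g=4$, $k=\bar\bF_p$ and stable curves, the existence of one such
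curve is due to Shankar and Tsimerman \cite[\S 2.3]{ST}.

Over general fields the condition on the $p$-rank of a fourfold cannot be
weakened. For $s=0,1$ we have $\dim W_s=10-s$, while the smooth genus 4
curves of $p$-rank $4-s$ depend on $9-s$ moduli, see Faber and van der
Geer \cite{FG}. By Lemma \ref{miss}, the generic fourfold of $p$-rank 3
or 4 is isogenous to no Jacobian.
\end{remark}

\begin{remark}
For $g\geq 7$ the codimension $(g-2)(g-3)/2$ of the Torelli locus exceeds
$\lfloor (g-1)^2/4\rfloor$. So the Main Theorem gives no further
non-supersingular Jacobians.
\end{remark}

\end{document}
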